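\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Abelian High Dimensional Expanders of\\ Polynomial and Quasipolynomial Degree}
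\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give two constructions of Cayley complexes over $\F_2^n$ in which every link is a two-sided
$\lambda$-spectral expander, for any fixed $\lambda>0$ and all large $n$.

The first works in every dimension $d$ and has quasipolynomial degree
$\exp((\log n)^{O(d^2\log d)})$. For $d\ge3$ and small $\lambda$, the best previous bound was
$\exp(n^\varepsilon)$, due to Dikstein, Liu and Wigderson. Its proof is a dimension count in the
style of Golod and Shafarevich.

The second has polynomial degree $n^{O(\log(2/\lambda))}$ in every dimension $d\le7$. Polynomial
degree with arbitrarily small $\lambda$ was previously known only for $d=2$, by work of Mao. This
construction comes from the basic representation of the affine Lie algebra of type $E_8$.

Both constructions produce sparse expanding Grassmann posets, through a common reduction to a
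problem about functions on a finite group. Polynomial degree for $d\ge8$ remains open.
\end{abstract}

\section{Introduction}

A high dimensional expander (HDX) is a simplicial complex in which the neighborhood of every face
is an expander graph. Sparse HDXs are much harder to find than sparse expander graphs, and the
standard examples of bounded degree come from nonabelian groups \cite{LSV05,KO18}. It is natural to
ask how sparse an HDX can be if it is invariant under the translations of $\F_2^n$.

For graphs the answer is classical. A connected Cayley graph over $\F_2^n$ needs $n$ generators, and
$O(n)$ random generators give an expander \cite{AR94}. In higher dimensions the generators must also
satisfy many short linear relations, since every triangle gives a relation $a+b+c=0$. The difficulty
is to have enough relations for the links to expand, while the generators still span a large space.

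\subsection{Local spectral expanders}

Let $X$ be a pure $d$-dimensional simplicial complex, with the uniform distribution on its
$d$-faces. The \emph{link graph} of a face $\sigma$ with at most $d-1$ vertices is the weighted
graph whose random edge is obtained by picking a $d$-face $\tau\supseteq\sigma$ and then two
distinct vertices of $\tau\setminus\sigma$.

\begin{definition}
The complex $X$ is a \emph{$\lambda$-local spectral expander} if, in every link graph (including
that of the empty face), all nontrivial eigenvalues of the random walk lie in $[-\lambda,\lambda]$.
It is a \emph{Cayley complex} over $\F_2^n$ if its vertex set is $\F_2^n$ and it is invariant under
translations. Its \emph{degree} is the number of edges at a vertex.
\end{definition}

\paragraph{Previous constructions.}
Conlon \cite{Con19} and Conlon, Tidor and Zhao \cite{CTZ20} built Cayley hypergraphs over $\F_2^n$
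of polynomial degree whose walks on faces mix rapidly, but whose links do not have small
eigenvalues. Golowich \cite{Gol23} obtained arbitrarily small $\lambda$ with degree
$2^{O(\sqrt n)}$, by sparsifying the Grassmann poset with low rank matrices. Dikstein, Liu and
Wigderson \cite{DLW25} iterated this sparsification and reached degree $2^{n^\varepsilon}$ for all
fixed $d,\lambda,\varepsilon$. They asked whether the degree can be polynomial in $n$.

Mao \cite{Mao26} recently answered this for $d=2$, with degree $n^{O(\log(2/\lambda))}$, using
determinants attached to algebraic curves. He also gave weighted $d$-dimensional complexes of degree
$O_d(n)$ whose links of codimension two have eigenvalue bound $1/d$. He left open the case $d\ge3$,
$\lambda<1/d$. In that range, $2^{n^\varepsilon}$ has to our knowledge remained the best bound for
small $\lambda$.

\paragraph{Our results.}
Our first theorem applies in all dimensions.

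\begin{theorem}\label{thm:quasi}
Let $d\ge2$ and $\lambda\in(0,1)$, and put $C_d=6d^2\ln(12d^3)$. For every $n\ge n_0(d,\lambda)$
there is a $d$-dimensional Cayley $\lambda$-local spectral expander over $\F_2^n$ of degree at most
$\exp\big((\ln n)^{C_d}\big)$.
\end{theorem}

The second answers the questions of \cite{DLW25,Mao26} up to dimension seven.

\begin{theorem}\label{thm:poly}
There is an absolute constant $c$ such that the following holds. Let $2\le d\le7$ and
$\lambda\in(0,1)$. For every $n\ge n_0(\lambda)$ there is a $d$-dimensional Cayley $\lambda$-local
spectral expander over $\F_2^n$ of degree at most $n^{c\log(2/\lambda)}$.
\end{theorem}

In both theorems, the generators and the link of a vertex can be listed by a deterministic algorithm
in time polynomial in the stated degree bound. Both follow from the same bounds for expanding
Grassmann posets (Theorem~\ref{thm:posets}).

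\subsection{The common structure of the two constructions}

Let $U=\F_q^D$, where $q$ is a large power of two and $D\ge d$. We look for a finite group $G$
generated by $m$ copies $x_1(U^*),\dots,x_m(U^*)$ of the additive group of the dual space, any two
of which generate a group of Heisenberg type. We call $f:G\to U^*$ a \emph{section} if
\begin{equation}\label{eq:section}
 f(x_i(z)g)-f(g)\in\F_q\, z\qquad\text{for all } i\in[m],\ z\in U^*,\ g\in G .
\end{equation}
We show that $n$ independent sections give a Cayley HDX over $\F_2^n$ of degree polynomial in $q|G|$.

To see why, take one copy of $U$ for each $g\in G$. Glue the copies at $g$ and $x_i(z)g$ along the
hyperplane $\ker z$. The Heisenberg relations make all links of the glued object expand, and
\eqref{eq:section} says that the linear forms $f(g)$ agree on the overlaps. The sections may fail to
distinguish different points of the glued object. We repair this by adding $O(\log(q|G|))$
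coordinates and sparsifying according to a pseudorandom labeling of subspaces.

\paragraph{Proof overview.}
It remains to find small groups with many sections. For Theorem~\ref{thm:quasi}, $G$ is a group of
units in a truncated monomial algebra. We regard \eqref{eq:section} as a linear system on
polynomials of bounded weighted degree. Each generator contributes slightly less than one equation
per component of $f$. Because of this saving, there is a weight at which the unknowns outnumber the
equations and the Hilbert series of $G$ is already very large.

For Theorem~\ref{thm:poly}, $G$ is a subgroup of $E_8(\F_q[t]/(t^{4k}))$, so $\log_q|G|=O(k)$.
Matrix coefficients of the basic representation of affine $E_8$ give $2^k$ independent sections.

\paragraph{Origins of the ideas.}
The passage from Grassmann posets to Cayley complexes, and the use of linear functions on a poset as
coordinates, are due to Golowich \cite{Gol23}. Expansion from pairwise Heisenberg relations goes back
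to work on property (T) \cite{DJ02,EJ10}, and was brought to HDXs by Kaufman and Oppenheim
\cite{KO18}. Pruning a complex according to random group labels appears in \cite{Dik23}. Our
dimension count adapts the Golod--Shafarevich inequality \cite{GS64}. Its use for groups with
property (T), and for finite index subgroups, was developed by Ershov and Jaikin-Zapirain (see
\cite{Ers11} and its appendices). The matrix coefficients in Theorem~\ref{thm:poly} play the role
of the determinants in \cite{Mao26}.

\subsection{Open questions}

We do not prove that polynomial degree is possible in every dimension. The proof of
Theorem~\ref{thm:poly} uses a particular configuration of ten vectors in the $E_8$ lattice, and we
know no substitute for it when $d\ge8$. By Proposition~\ref{prop:reduction}, it would suffice to
find groups as above with $|G|^{\Omega(1)}$ independent sections, for each $D$ and a suitable fixed
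$m$ and large $q$. We also do not know whether degree $O_\lambda(n)$ is possible for small $\lambda$,
even when $d=2$.

\subsection{Organization of this paper}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:reduction} proves the reduction and
derives the main theorems from two lemmas. These are proved in Sections~\ref{sec:words}
and~\ref{sec:e8}, which are independent of each other. The appendices contain two standard
estimates.

\section{Preliminaries}\label{sec:prelim}

We write $[m]=\{1,\dots,m\}$ and $[a,b]=aba^{-1}b^{-1}$. The notation $x=(1\pm\varepsilon)y$ means
$|x-y|\le\varepsilon y$.

\subsection{Graphs and expansion}

A weighted graph is a symmetric probability distribution $p(v,v')$ on pairs of vertices, with
positive marginal $p(v)$. Put $\norm\phi^2=\sum_vp(v)\phi(v)^2$. The graph is a
\emph{$\lambda$-expander} if all eigenvalues of its random walk, except for one copy of the
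eigenvalue $1$, lie in $[-\lambda,\lambda]$. By the Courant--Fischer theorem, for $\lambda<1$ this
holds if there is a real linear functional $\psi$ such that
\begin{equation}\label{eq:criterion}
 \Big|\sum_{v,v'}p(v,v')\phi(v)\phi(v')-\psi(\phi)^2\Big|\le\lambda\norm\phi^2
 \qquad\text{for all real }\phi .
\end{equation}

\subsection{Grassmann posets and Cayley complexes}

A \emph{$d$-dimensional Grassmann poset} is a family $Y$ of subspaces of an $\F_2$-vector space that
is closed under taking subspaces, and whose maximal members have dimension $d$. Its $j$-dimensional
members form $Y(j)$. For $W\in Y(j)$ with $j\le d-2$, a random edge of the \emph{link graph} $Y_W$
is obtained by picking a uniform $T\in Y(d)$ containing $W$, and then a uniform pair $v,v'\in T$
that is independent modulo $W$. We call $Y$ \emph{$\lambda$-expanding} if every $Y_W$ is a
$\lambda$-expander.

\begin{proposition}[\cite{Gol23}]\label{prop:basification}
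Let $\lambda\in(0,1)$, and let $Y$ be a $d$-dimensional $\frac\lambda2$-expanding Grassmann poset
that spans $\F_2^n$. The sets $\{x,x+v_1,\dots,x+v_d\}$, where $x\in\F_2^n$ and $v_1,\dots,v_d$ is a
basis of a member of $Y(d)$, are the $d$-faces of a Cayley $\lambda$-local spectral expander of
degree $|Y(1)|$.
\end{proposition}

\begin{proof}
The link graph of $\{x,x+v_1,\dots,x+v_j\}$ is a translate of $Y_W$ for $W=\spn{v_1,\dots,v_j}$. The
underlying graph is connected because $Y$ spans. Oppenheim's theorem \cite{Opp18} says that a
connected complex whose vertex link graphs are $\eta$-expanders has an underlying graph that is an
$\frac{\eta}{1-\eta}$-expander. Apply it with $\eta=\lambda/2$.
\end{proof}

\section{Expanding Grassmann posets from groups}\label{sec:reduction}

By Proposition~\ref{prop:basification}, Theorems~\ref{thm:quasi} and~\ref{thm:poly} follow from the
next statement, after replacing $\lambda$ by $\lambda/2$ and adjusting $c$.

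\begin{theorem}\label{thm:posets}
Let $d\ge2$, $\lambda\in(0,1)$ and $n\ge n_0(d,\lambda)$. There is a $d$-dimensional
$\lambda$-expanding Grassmann poset $Y$ spanning $\F_2^n$ with $|Y(1)|\le\exp((\ln n)^{C_d})$. If
$d\le7$, there is one with $|Y(1)|\le n^{c\log(2/\lambda)}$, where $c$ is an absolute constant.
\end{theorem}

Throughout, $q$ is a power of two and $U=\F_q^D$. Elements of the dual space $U^*$ are written
$z=(z_1,\dots,z_D)$.

\begin{definition}\label{def:system}
A \emph{$(D,m,q)$-system} is a finite group $G$ with homomorphisms $x_1,\dots,x_m:U^*\to G$ whose
images generate $G$, such that for all $i\ne j$, $z,z'\in U^*$ and $c\in\F_q$:
\begin{enumerate}
\item $[x_i(z),x_j(z')]$ commutes with $x_i(U^*)$ and with $x_j(U^*)$;
\item $[x_i(cz),x_j(z')]=[x_i(z),x_j(cz')]$.
\end{enumerate}
The $\F_q$-space of functions $f:G\to U^*$ that satisfy \eqref{eq:section} is denoted $\cL$.
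\end{definition}

\begin{proposition}\label{prop:reduction}
For every $D$ there is a constant $K$ with the following property. Let $2\le d\le D$ and
$\lambda\in(0,1)$, and let $G$ be a $(D,m,q)$-system with $q\ge(200m^2/\lambda)^2$. For every
integer $n$ with
\[ K\log_2(q|G|)\le n\le\dim\cL \]
there is a $d$-dimensional $\lambda$-expanding Grassmann poset $Y$ spanning $\F_2^n$ with
$|Y(1)|\le(q|G|)^K$. Given the system, $Y$ can be computed in time $(q|G|)^{O_D(1)}$.
\end{proposition}

\begin{lemma}\label{lem:words}
For all $D\ge2$, $q$ and $\ell\ge1$ there is a $(D,12D^2,q)$-system with
\[
 \log_q|G|\le2(12D^3)^\ell\qquad\text{and}\qquad
 \dim\cL\ge\frac1{4D}\exp\Big(\frac1{24D^3}\Big(1+\frac1{5D^2}\Big)^{\ell-1}\Big).
\]
\end{lemma}

\begin{lemma}\label{lem:e8}
For all $q$ and $k\ge1$ there is a $(7,3,q)$-system with $\log_q|G|\le992k$ and $\dim\cL\ge2^k$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:posets}, assuming these three statements]
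In each case let $q$ be the least power of two allowed by Proposition~\ref{prop:reduction}.

For the first bound, use Lemma~\ref{lem:words} with $D=d$ and the least $\ell$ for which its lower
bound on $\dim\cL$ is at least $n$. Since $\ln(1+x)\ge0.975x$ for $0\le x\le1/20$, we have
$\ell\le5.2d^2\ln\ln n+O_d(1)$. Hence
\[ \log(q|G|)=O_{d,\lambda}\big((\ln n)^{5.2d^2\ln(12d^3)}\big)=o\big((\ln n)^{C_d}\big), \]
and Proposition~\ref{prop:reduction} applies for large $n$.

For the second bound, use Lemma~\ref{lem:e8} with $k=\lceil\log_2n\rceil$. Then
$q|G|\le n^{O(\log q)}$ and $\log q=O(\log(2/\lambda))$, with absolute implied constants.
\end{proof}

The groups in the two lemmas are generated by explicit elements of an algebra, or explicit matrices,
so they can be enumerated. This gives the algorithmic claim of the introduction.

\subsection{A roadmap for Proposition~\ref{prop:reduction}}

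We first build an expanding poset inside a space of dimension $O_D(\log(q|G|))$, without using the
sections. We then use the sections to embed the same poset in $\F_2^n$. Two lemmas are needed.

For an $\F_q$-subspace $A\subseteq U$, let $G_A$ be the subgroup generated by all $x_i(z)$ with
$z|_A=0$. Thus $G_0=G$, and $G_{A'}\subseteq G_A$ whenever $A\subseteq A'$. Let $\Pi_A$ be the
orthogonal projection of $\ell^2(G)$ onto the functions that are constant on each coset $G_Ag$.

\begin{lemma}\label{lem:angle}
If $q\ge16m^2$, then $\norm{\Pi_A\Pi_{A'}-\Pi_{A\cap A'}}\le24m^2/\sqrt q$ for all
$\F_q$-subspaces $A,A'\subseteq U$.
\end{lemma}

This is proved in Appendix~\ref{app:angle}. For the second lemma, let $L$ be the least power of two
with $L\ge q|G|$, and let $\Lambda$ be a set of $L$ labels that contains $G$. Let $\gamma$ be the
number of subspaces of $\F_2^{d+1}$, and put
\[ \varepsilon=L^{-2(D+2\gamma+3)},\qquad 2^s=L^b, \]
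where $b$ is a sufficiently large integer depending only on $D$. In particular
$2^d\le\varepsilon2^s$.

For a subspace $F\subseteq\F_2^s$ of dimension $j\le d$, let $\cC(F)$ be the set of subspaces of
$F\oplus\F_2$ that are not contained in $F$. Its size $\gamma_j\le\gamma$ depends only on $j$. For
$y\notin F$ and $C\in\cC(F)$, put $C_y=\{w+cy:(w,c)\in C\}$. These are exactly the subspaces of
$F+\spn y$ that are not contained in $F$. Given a labeling $h$ of subspaces, the \emph{profile of
$y$ over $F$} is the function $C\mapsto h(C_y)$ on $\cC(F)$.

\begin{lemma}\label{lem:labels}
There is a map $h$ from the subspaces of $\F_2^s$ of dimension at most $d+1$ to $\Lambda$ with the
following property. For every $F$ of dimension $j\le d$, each function $\cC(F)\to\Lambda$ is the
profile of $(1\pm\varepsilon)M_j$ vectors $y\notin F$, where $M_j=2^sL^{-\gamma_j}$. Such an $h$ can
be found in time $2^{O_d(s)}$.
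\end{lemma}

This is proved in Appendix~\ref{app:labels}. Fix such an $h$.

\subsection{The construction of the poset}

We work in the $\F_2$-space $\F_2^s\times U$. The \emph{type} of a vector $(y,u)$ is $u$. For an
$\F_2$-subspace $B$, let $\bar B$ be its projection to $\F_2^s$, and let $A(B)\subseteq U$ be the
$\F_q$-span of the types of its vectors. Call $B$ \emph{generic} if
\[ \dim_{\F_2}B=\dim_{\F_2}\bar B=\dim_{\F_q}A(B)\le d. \]
Subspaces of generic subspaces are generic.

Fix an ordering of $G$. For generic $B$ and $g\in G$, let $r(B,g)$ be the first element of the coset
$G_{A(B)}g$ if $\dim B<d$, and let $r(B,g)=g$ if $\dim B=d$.

\begin{definition}
A subspace $B$ is \emph{$g$-consistent} if it is generic and $h(\bar B')=r(B',g)$ for every nonzero
subspace $B'\subseteq B$. Let $O(B)$ be the set of $g\in G$ for which $B$ is $g$-consistent, and let
$Y=\{B:O(B)\ne\emptyset\}$.
\end{definition}

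If $B'\subseteq B$ then $O(B)\subseteq O(B')$, so $Y$ is closed under taking subspaces. For
$B\in Y(d)$ the set $O(B)$ has one element. For $B\in Y$ of smaller dimension it is one coset
$G_{A(B)}g$, because $G_{A(B)}\subseteq G_{A(B')}$ for all $B'\subseteq B$.

\begin{claim}\label{claim:extend}
Let $B$ be $g$-consistent of dimension $j<d$, and let $u\in U\setminus A(B)$. There are
$(1\pm\varepsilon)M_j$ vectors $y$ for which $B+\spn{(y,u)}$ is $g$-consistent.
\end{claim}

\begin{proof}
The condition is that $y\notin\bar B$ and that $y$ has one particular profile over $\bar B$, which
is determined by $B$, $u$ and $g$. Apply Lemma~\ref{lem:labels}.
\end{proof}

Thus $Y$ is a $d$-dimensional Grassmann poset, and $|Y(1)|\le2^sq^D$. Put $N_j=q^D-q^j$. For
$B\in Y(j)$, let $e(B)$ be the number of sequences $(v_{j+1},\dots,v_d)$ with
$B+\spn{v_{j+1},\dots,v_d}\in Y(d)$. Each member of $Y(d)$ is $g$-consistent for exactly one $g$.
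Repeated use of Claim~\ref{claim:extend} therefore gives
\begin{equation}\label{eq:count}
 (1-\varepsilon)^d\le\frac{e(B)}{|O(B)|\prod_{i=j}^{d-1}N_iM_i}\le(1+\varepsilon)^d .
\end{equation}

\subsection{Expansion of the links}

Fix $W\in Y(j)$ with $j\le d-2$. Write $A=A(W)$ and $M=M_j$, and let $\mu$ be the uniform measure on
the coset $O(W)$. The vertex set of $Y_W$ is $\cV=\{v\notin W:W+\spn v\in Y\}$. For $v\notin W$ put
$O_v=O(W+\spn v)$. Put $O_{vv'}=O(W+\spn{v,v'})$ if $v,v'$ are independent modulo $W$, and
$O_{vv'}=\emptyset$ otherwise.

Let $\kappa=M_{j+1}/M_j=L^{-(\gamma_{j+1}-\gamma_j)}$ and $\delta=3d\varepsilon$. By
\eqref{eq:count}, the weights of $Y_W$ satisfy
\begin{equation}\label{eq:weights}
 p(v)=(1\pm\delta)\frac{\mu(O_v)}{N_jM},\qquad
 p(v,v')=(1\pm\delta)\frac{\mu(O_{vv'})}{\kappa N_jN_{j+1}M^2}.
\end{equation}
Let $I(v,v')$ be $1$ if the types of $v,v'$ are $\F_q$-independent modulo $A$, and $0$ otherwise.
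Define a symmetric matrix on $\cV$ by
\[ E(v,v')=\kappa^{-1}\mu(O_{vv'})-I(v,v')\,\mu(O_v\cap O_{v'}). \]
Its entries have absolute value at most $L^\gamma$. The same formula gives $0$ when $v'\notin W$ lies
outside $\cV$.

\paragraph{Step I: removing the labeling.}

\begin{claim}\label{claim:error}
$\norm E\le2\sqrt\varepsilon\,2^sq^DL^\gamma$.
\end{claim}

\begin{proof}
Take $v=(y,u)$ and $v''=(y'',u'')$ in $\cV$, and suppose first that $y,y''$ are independent modulo
$\bar W$. Put $F=\bar W+\spn{y,y''}$, which has dimension $j+2\le d$. Fix $u'\notin A$ and consider
$v'=(y',u')$ with $y'\notin F$. The product $E(v,v')E(v'',v')$ is a function of the profile of $y'$
over $F$. We show that its average over all profiles is zero.

Call a subspace of $\bar W+\spn{y,y'}$ \emph{mixed for $v$} if it lies in neither $\bar W+\spn y$
nor $\bar W+\spn{y'}$. There are $\gamma_{j+1}-\gamma_j$ of these, and none lies in $F$. Define the
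subspaces mixed for $v''$ in the same way. The two families are disjoint, since
$\bar W+\spn{y,y'}$ and $\bar W+\spn{y'',y'}$ meet in $\bar W+\spn{y'}$. So neither $O_{v'}$ nor
$E(v'',v')$ depends on the labels of the subspaces mixed for $v$.

Choose these labels uniformly, keeping all other labels fixed. If $I(v,v')=0$ then $E(v,v')=0$. If
$I(v,v')=1$, then $O_{vv'}\subseteq O_v\cap O_{v'}$, and each $g\in O_v\cap O_{v'}$ lies in
$O_{vv'}$ with probability exactly $\kappa$. In both cases $E(v,v')$ has mean zero, as required.

By Lemma~\ref{lem:labels}, the sum of $E(v,v')E(v'',v')$ over $y'\notin F$ has absolute value at
most $\varepsilon2^sL^{2\gamma}$. The vectors $y'\in F$ contribute at most $2^dL^{2\gamma}$. Summing
over $u'$ gives
\[ |E^2(v,v'')|\le2\varepsilon2^sq^DL^{2\gamma}. \]
For each $v$, there are at most $2^dq^D$ vertices $v''$ with $y''\in y+\bar W$. For these we use the
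trivial bound $2^sq^DL^{2\gamma}$. Every row of $E^2$ therefore has $\ell^1$-norm at most
$3\varepsilon(2^sq^DL^\gamma)^2$.
\end{proof}

\paragraph{Step II: bounding the main term.}
Let $\phi:\cV\to\mathbb R$. For $u\notin A$ define a function on $O(W)$ by
\[ \phi_u(g)=\frac1M\sum_{\substack{v\in\cV\text{ of type }u\\ g\in O_v}}\phi(v). \]
Each $O_v$ in the sum is a coset of $G_{A+\F_qu}$, so $\phi_u$ is invariant under this group. The
sum has at most $(1+\varepsilon)M$ terms by Claim~\ref{claim:extend}. Cauchy--Schwarz and
\eqref{eq:weights} give
\[
 \E_u\norm{\phi_u}_\mu^2\le(1+\varepsilon)\sum_v\frac{\mu(O_v)}{N_jM}\phi(v)^2\le2\norm\phi^2 .
\]
Let $(u,u')$ be uniform among the $N_jN_{j+1}$ pairs that are independent modulo $A$. By
\eqref{eq:weights} and the definition of $E$,
\begin{equation}\label{eq:form}
 \Big|\sum_{v,v'}p(v,v')\phi(v)\phi(v')-\E_{u,u'}\langle\phi_u,\phi_{u'}\rangle_\mu\Big|
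 \le2\delta\norm\phi^2+\frac{\norm E\sum_v\phi(v)^2}{N_jN_{j+1}M^2}.
\end{equation}
Since $\mu(O_v)\ge1/L$, we have $\sum_v\phi(v)^2\le2LN_jM\norm\phi^2$. By Claim~\ref{claim:error},
the last term in \eqref{eq:form} is at most
$4\sqrt\varepsilon L^{D+2\gamma+1}\norm\phi^2=4L^{-2}\norm\phi^2$. As $\lambda\ge200/L$, the right
side of \eqref{eq:form} is at most $\frac\lambda2\norm\phi^2$.

Let $a_u$ be the mean of $\phi_u$, and let $\eta=24m^2/\sqrt q$. The spaces $A+\F_qu$ and
$A+\F_qu'$ meet in $A$, and $O(W)$ is a single coset of $G_A$. So Lemma~\ref{lem:angle} gives
\[
 |\langle\phi_u,\phi_{u'}\rangle_\mu-a_ua_{u'}|\le\eta\norm{\phi_u}_\mu\norm{\phi_{u'}}_\mu .
\]
The pair $(u,u')$ is a uniform edge of a complete multipartite graph with at least $q+1$ equal
parts, one for each line of $U/A$. This graph is a $\frac1q$-expander. With $\psi(\phi)=\E_ua_u$, we
conclude that
\[
 \Big|\E_{u,u'}\langle\phi_u,\phi_{u'}\rangle_\mu-\psi(\phi)^2\Big|
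 \le\Big(\eta+\frac1q\Big)\E_u\norm{\phi_u}_\mu^2\le\frac\lambda2\norm\phi^2 .
\]
Together with \eqref{eq:form} this proves \eqref{eq:criterion}. Hence $Y$ is $\lambda$-expanding.

\subsection{Embedding the poset}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Let $S$ be the union of the members of $Y$. Let $\Lin(Y)$ be the space of functions $S\to\F_2$ that
are linear on each member of $Y$. For $f\in\cL$ and $v=(y,u)\in S$ put
\[ \hat f(v)=\mathrm{Tr}_{\F_q/\F_2}\big(f(g)(u)\big),\qquad\text{where }g\in O(\spn v). \]
This does not depend on $g$. Indeed, $O(\spn v)$ is a coset of $G_{\F_qu}$, and \eqref{eq:section}
shows that $f(x_i(z)g)(u)=f(g)(u)$ whenever $z(u)=0$. On a member $B\in Y$ we may use one
$g\in O(B)$ for all $v\in B$. So $\hat f\in\Lin(Y)$.

By Claim~\ref{claim:extend} with $B=0$, every pair $(g,u)$ with $u\ne0$ occurs for some $v\in S$. The
trace form is nondegenerate, so the $\F_2$-linear map $f\mapsto\hat f$ is injective. Thus
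$\dim\Lin(Y)\ge\dim\cL\ge n$.

The coordinate functions of $\F_2^s\times U$ span a subspace of $\Lin(Y)$ of dimension at most
$s+D\log_2q$, which is at most $n$ if $K$ is large enough. Extend it to an $n$-dimensional subspace
$H\subseteq\Lin(Y)$. Evaluation defines a map $S\to H^*\cong\F_2^n$. It is linear on each member of
$Y$, its image spans $H^*$, and it is injective because $H$ contains the coordinate functions. The
image of $Y$ is therefore a Grassmann poset spanning $\F_2^n$ with the same link graphs as $Y$.

It has at most $2^sq^D\le(q|G|)^K$ one-dimensional members. All the steps are enumerations or
Gaussian eliminations of size $(q|G|)^{O_D(1)}$.
\end{proof}

\section{Quasipolynomial degree in every dimension}\label{sec:words}

In this section we prove Lemma~\ref{lem:words}. Put $m=12D^2$.

\subsection{The group}

A \emph{letter} is a pair $(i,a)\in[m]\times[D]$, and $i$ is its \emph{color}. A word is
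\emph{admissible} if it has length at most $\ell$ and no two letters of the same color occur at
distance one or two. Let $\mathcal A$ be the free associative $\F_q$-algebra on the letters, modulo
the span of the inadmissible words. This span is an ideal, and the admissible words form a basis of
$\mathcal A$. Put
\[ x_i(z)=1+\sum_{a=1}^Dz_a\cdot(i,a), \]
and let $G$ be the group generated by these units. Every element of $G$ has constant term $1$, so
$\log_q|G|\le\sum_{j=1}^\ell(mD)^j\le2(12D^3)^\ell$.

A product of two letters of the same color vanishes, so each $x_i$ is a homomorphism. A product of
three letters that use only two colors also vanishes. Hence, for $x_i(z)=1+X$ and $x_j(z')=1+X'$,
\[ [x_i(z),x_j(z')]=1+XX'-X'X . \]
This element commutes with all letters of colors $i$ and $j$, and $XX'-X'X$ is $\F_q$-bilinear in
$(z,z')$. So $G$ is a $(D,m,q)$-system.

\subsection{Polynomials of bounded degree}

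For an admissible word $w$, let $c_w(g)$ be the coefficient of $w$ in $g\in G$. Give $c_w$ degree
$|w|$. Let $\cO_j$ be the space of functions on $G$ spanned by the monomials in the $c_w$ of total
degree at most $j$. Put $h_j=\dim\cO_j$, with $h_j=0$ for $j<0$, and $H(\tau)=\sum_jh_j\tau^j$. This
series converges for $0<\tau<1$, since $h_j\le|G|$.

\begin{claim}\label{claim:hilbert}
Let $k=(D(m-3))^{\ell-1}$. For $0<\tau<1$ we have $(1-\tau)H(\tau)\ge(1+\tau^\ell)^k$.
\end{claim}

\begin{proof}
Call an admissible word of length $\ell$ \emph{special} if its first letter has color $1$ and no
other letter does. At least $m-3$ colors are available at each later position, so we can fix $k$
special words.

For a special word $w=w_1\cdots w_\ell$, the iterated group commutator
$[\dots[1+w_1,1+w_2],\dots,1+w_\ell]$ equals $1+P_w$, where $P_w$ is the corresponding iterated Lie
bracket of the letters. This holds because words longer than $\ell$ vanish. The only term of $P_w$
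that begins with color $1$ is $w$ itself. Also $(1+P)(1+P')=1+P+P'$ for $P,P'$ homogeneous of degree
$\ell$.

It follows that the $k$ chosen coordinates $c_w$ take every value in $\{0,1\}^k$ on $G$. Their
multilinear monomials are therefore linearly independent functions, and
$h_j\ge\sum_{r\le j/\ell}\binom kr$. Multiply by $\tau^j$ and sum over $j$.
\end{proof}

\begin{claim}\label{claim:gs}
For every $j\ge0$,
\[ \dim\cL\ge Dh_j-m(D^2-1)h_{j-1}-m\sum_{r\ge2}D^{r+1}h_{j-r}. \]
\end{claim}

\begin{proof}
If $w=(i,a)w'$ then $c_w(x_i(z)g)=c_w(g)+z_ac_{w'}(g)$. If $w$ does not begin with color $i$ then
$c_w(x_i(z)g)=c_w(g)$. Every $F:G\to\F_q$ has a unique expansion
\[
 F(x_i(z)g)=\sum_{\alpha\in\{0,\dots,q-1\}^D}z^\alpha\,(\partial_{i,\alpha}F)(g),
\]
where the operators $\partial_{i,\alpha}$ are linear and $\partial_{i,0}F=F$. The substitution above
is homogeneous when each $z_a$ has degree one, and reducing by $z_a^q=z_a$ only lowers $|\alpha|$.
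Hence $\partial_{i,\alpha}$ maps $\cO_j$ into $\cO_{j-|\alpha|}$. Write $\partial_{i,a}$ when
$\alpha$ is the $a$-th unit vector.

Consider $f=(f_1,\dots,f_D)\in\cO_j^D$, and impose for each color $i$ the conditions
\[
 \partial_{i,a}f_b=0\quad(a\ne b),\qquad
 \partial_{i,a}f_a=\partial_{i,1}f_1\quad(a\ne1),\qquad
 \partial_{i,\alpha}f_b=0\quad(|\alpha|\ge2).
\]
They give $f(x_i(z)g)=f(g)+(\partial_{i,1}f_1)(g)\,z$, so every solution is a section. For each $i$,
the first two families consist of $D^2-1$ equations in $\cO_{j-1}$. For each $r\ge2$, the third has
at most $D\cdot D^r$ equations in $\cO_{j-r}$. Subtract the number of scalar equations from the
number $Dh_j$ of unknowns.
\end{proof}

\subsection{Counting sections}

\begin{proof}[Proof of Lemma~\ref{lem:words}]
Put $\beta=1+\frac1{2D^2}$ and $\tau=\beta/(mD)$. Multiply the inequality of Claim~\ref{claim:gs} by
$(1-\tau)\tau^j$ and sum over $j\ge0$. This gives
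\[
 \dim\cL\ge(1-\tau)H(\tau)\Big(D-m(D^2-1)\tau-\frac{mD^3\tau^2}{1-D\tau}\Big).
\]
We have
\[
 m(D^2-1)\tau=\beta\Big(D-\frac1D\Big)\le D-\frac1{2D},\qquad
 \frac{mD^3\tau^2}{1-D\tau}=\frac{\beta^2}{12D(1-\beta/m)}\le\frac1{4D}.
\]
So the expression in parentheses is at least $\frac1{4D}$. By Claim~\ref{claim:hilbert},
\[ \dim\cL\ge\frac{(1+\tau^\ell)^k}{4D}\ge\frac{\exp(k\tau^\ell/2)}{4D}. \]
Finally, $k\tau^\ell=\tau\,(D(m-3)\tau)^{\ell-1}$, where $\tau\ge1/(12D^3)$ and
\[
 D(m-3)\tau=\Big(1+\frac1{2D^2}\Big)\Big(1-\frac1{4D^2}\Big)\ge1+\frac1{5D^2}.\qedhere
\]
\end{proof}

\section{Polynomial degree up to dimension seven}\label{sec:e8}

In this section we prove Lemma~\ref{lem:e8}. Let $\Phi\subset\mathbb R^8$ be the root system $E_8$.
It consists of the vectors $\pm\mathbf e_a\pm\mathbf e_b$ with $a\ne b$, and the vectors
$(\pm\frac12,\dots,\pm\frac12)$ with an even number of minus signs. Let $Q$ be its root lattice. Let
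$\fg$ be the split Lie algebra of type $E_8$ over $\Q$, with Chevalley basis vectors $e_\alpha$ and
coroots $h_\alpha$. Put $R=\F_q[t]/(t^{4k})$.

\subsection{Preliminaries on the Steinberg group and the basic representation}

The \emph{Steinberg group} $\St(\Phi,R)$ has generators $x_\alpha(p)$, for $\alpha\in\Phi$ and
$p\in R$. Since $R$ has characteristic two, its relations are
\begin{equation}\label{eq:steinberg}
 x_\alpha(p)x_\alpha(p')=x_\alpha(p+p'),\qquad
 [x_\alpha(p),x_{\alpha'}(p')]=
 \begin{cases}x_{\alpha+\alpha'}(pp')&\text{if }(\alpha,\alpha')=-1,\\
 1&\text{if }(\alpha,\alpha')\ge0.\end{cases}
\end{equation}
We use three published facts.

\begin{enumerate}
\item[(F1)] \emph{The natural map from $\St(\Phi,R)$ to the Chevalley group $E_8(R)$ is injective.}
Over a local ring its kernel is generated by Steinberg symbols \cite[Theorem~2.13]{Ste73}. These come
from a subsystem of type $A_2$, and the unstable groups $K_2(r,R)$, $r\ge3$, are trivial for a
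truncated polynomial ring over a finite field \cite{DS75}. In particular,
$|\St(\Phi,R)|\le|R|^{248}=q^{992k}$.

\item[(F2)] The affine Lie algebra $\fg[t,t^{-1}]\oplus\Q\mathbf c$ has a \emph{basic
representation} $V=\bigoplus_{\mu\in Q,\,r\in\Z}V_{\mu,r}$, on which $\mathbf c$ acts as $1$
\cite{FK80}, \cite[Chapter~12]{Kac90}. The space $V_{\mu,r}$ has $\fg$-weight $\mu$ and is finite
dimensional. It is zero if $r<|\mu|^2/2$, and one-dimensional if $r=|\mu|^2/2$. The operator
$e_\alpha t^j$ maps $V_{\mu,r}$ to $V_{\mu+\alpha,r-j}$. The commutator of $e_\alpha t^j$ and
$e_{-\alpha}t^{-j}$ is $\pm(h_\alpha+j\mathbf c)$, and $\fg[t]$ is a subalgebra.

\item[(F3)] There is a lattice $V_\Z\subset V$, which is the direct sum of full lattices in the
spaces $V_{\mu,r}$, that is preserved by all divided powers $(e_\alpha t^j)^r/r!$ \cite{Gar78}.
\end{enumerate}

Let $v_\mu$ generate $V_\Z\cap V_{\mu,|\mu|^2/2}$.

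\begin{claim}\label{claim:extremal}
If $(\mu,\alpha)+j\ge0$ then $e_\alpha t^jv_\mu=0$. If $(\mu,\alpha)+j=-1$ then
$e_\alpha t^jv_\mu=\pm v_{\mu+\alpha}$.
\end{claim}

\begin{proof}
We have $|\mu+\alpha|^2/2=|\mu|^2/2+(\mu,\alpha)+1$. By (F2), this gives the first statement. In the
second case it shows, with (F3), that $e_\alpha t^jv_\mu=av_{\mu+\alpha}$ and
$e_{-\alpha}t^{-j}v_{\mu+\alpha}=a'v_\mu$ for integers $a,a'$. The first statement gives
$e_{-\alpha}t^{-j}v_\mu=0$. Applying the commutator to $v_\mu$ shows that $aa'=\pm1$.
\end{proof}

\subsection{The group}

Consider the following ten vectors of $Q$:
\begin{gather*}
 \mu_1=0,\qquad\mu_a=\mathbf e_1+\mathbf e_a\quad(2\le a\le7),\\
 \nu_1=\mathbf e_1+\mathbf e_8,\qquad\nu_2=\mathbf e_1-\mathbf e_8,\qquad
 \nu_3=(\tfrac12,\dots,\tfrac12).
\end{gather*}
For $i\in[3]$ and $a\in[7]$, put $\rho_{i,a}=\mu_a-\nu_i\in\Phi$. Put $j_1=1$, and $j_a=0$ for
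$a\ge2$. Write $\delta_{ab}$ for the Kronecker symbol. Direct computation gives
\begin{equation}\label{eq:gram}
 (\rho_{i,a},\rho_{i',b})=\delta_{ab}+B_{ii'},\qquad
 B=\begin{pmatrix}1&-1&0\\-1&1&-1\\0&-1&1\end{pmatrix},
\end{equation}
and
\begin{equation}\label{eq:pairings}
 (\mu_a,\rho_{i,b})+j_b=\delta_{ab},\qquad(\nu_i,\rho_{i,a})+j_a=-1,\qquad
 \sum_{a=1}^7\mu_a=2\nu_1+3\nu_2+2\nu_3 .
\end{equation}
For $z\in\F_q^7$ define
\[ x_i(z)=\prod_{a=1}^7x_{\rho_{i,a}}(z_at^{j_a})\in\St(\Phi,R), \]
and let $G$ be the subgroup generated by these elements. By (F1), $\log_q|G|\le992k$.

\begin{claim}\label{claim:e8system}
$G$ is a $(7,3,q)$-system.
\end{claim}

\begin{proof}
By \eqref{eq:steinberg} and \eqref{eq:gram}, the factors of $x_i(z)$ commute, so $x_i$ is a
homomorphism. For $i\ne i'$, the $a$-th factor of $x_i(z)$ commutes with the $b$-th factor of
$x_{i'}(z')$ unless $B_{ii'}=-1$ and $a\ne b$. In that case their commutator is
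$x_\alpha(z_az'_bt^{j_a+j_b})$, where $\alpha=\rho_{i,a}+\rho_{i',b}$. For every $c\in[7]$,
\[ (\alpha,\rho_{i,c})=(\alpha,\rho_{i',c})=\delta_{ac}+\delta_{bc}\ge0 . \]
So these commutators commute with the images of $x_i$ and $x_{i'}$, and $[x_i(z),x_{i'}(z')]$ is
their product. It depends only on the products $z_az'_b$, which gives both conditions of
Definition~\ref{def:system}.
\end{proof}

\begin{claim}\label{claim:root}
Let $\theta=\rho_{1,2}$. Then $x_\theta(t^j)\in G$ for every $j\ge0$.
\end{claim}

\begin{proof}
Call a pair $(\alpha;j)$ \emph{present} if $x_\alpha(t^j)\in G$. Each $(\rho_{i,a};j_a)$ is present.
If $(\alpha;j)$ and $(\alpha';j')$ are present and $(\alpha,\alpha')=-1$, then
$(\alpha+\alpha';j+j')$ is present by \eqref{eq:steinberg}.

In the sequence $\rho_{1,1},\rho_{2,2},\rho_{3,3},\rho_{2,4},\rho_{1,5},\rho_{3,6}$, each term after
the first has inner product $-1$ with the sum of the preceding terms, by \eqref{eq:gram}. By the last
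identity in \eqref{eq:pairings}, the sum of all six is $-\rho$, where $\rho=\rho_{2,7}$. So both
$(\rho;0)$ and $(-\rho;1)$ are present.

Now $(\theta,\rho)=-1$ and $(\theta+\rho,-\rho)=-1$. If $(\theta;j)$ is present, then so is
$(\theta+\rho;j)$, and hence so is $(\theta;j+1)$. Since $(\theta;0)$ is present, the claim follows.
\end{proof}

\subsection{Sections from matrix coefficients}

Let $v=v_{-k\theta}$, and let $M_\Q\subset V$ be the $\fg[t]$-submodule generated by $v$. It lies in
the sum of the $V_{\mu,r}$ with $r\le k^2$, so it is finite dimensional. Put
$M=(M_\Q\cap V_\Z)\otimes\F_q$.

\begin{claim}\label{claim:action}
The group $\St(\Phi,R)$ acts on $M$, with $x_\alpha(ct^j)$ acting as
$\sum_{r\ge0}c^r\,(e_\alpha t^j)^r/r!$ for $c\in\F_q$ and $j\ge0$.
\end{claim}

\begin{proof}
We have $(-k\theta,\alpha)\ge-2k$ for every root $\alpha$. By Claim~\ref{claim:extremal},
$e_\alpha t^j$ kills $v$ for all $j\ge2k$. Taking commutators, $h_\alpha t^j$ kills $v$ for all
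$j\ge4k$. Thus the ideal $t^{4k}\fg[t]$ kills $v$, and therefore kills $M_\Q$.

Let $\mathfrak o=\Z[X]/(P)$, where $P$ is a monic lift of an irreducible polynomial of degree
$\log_2q$ over $\F_2$. This ring is torsion free, and $\mathfrak o/2\mathfrak o=\F_q$. For
$p=\sum_jc_jt^j\in\mathfrak o[t]$, the operator $e_\alpha p$ is nilpotent on
$M_\Q\otimes\mathfrak o$, and
\[ \exp(e_\alpha p)=\prod_j\sum_{r\ge0}c_j^r\,(e_\alpha t^j)^r/r! . \]
By the Baker--Campbell--Hausdorff formula, these operators satisfy \eqref{eq:steinberg} with $pp'$
replaced by $\pm pp'$. By (F3) they preserve $(M_\Q\cap V_\Z)\otimes\mathfrak o$. Their reductions
modulo $2$ depend only on the image of $p$ in $R$.
\end{proof}

For $\xi\in M$, let $\pi(\xi)\in\F_q^7$ be the vector of coefficients of
$v_{\mu_1},\dots,v_{\mu_7}$ in $\xi$. Let $\sigma_i(\xi)$ be the coefficient of $v_{\nu_i}$.

\begin{claim}\label{claim:twist}
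$\pi(x_i(z)\xi)=\pi(\xi)+\sigma_i(\xi)\,z$ for all $\xi\in M$, $i\in[3]$ and $z\in\F_q^7$.
\end{claim}

\begin{proof}
Expand the action of $x_i(z)$ as
\[ \sum_{\mathbf r\in\Z_{\ge0}^7}\ \prod_{b=1}^7z_b^{r_b}\,(e_{\rho_{i,b}}t^{j_b})^{r_b}/r_b! . \]
The term $\mathbf r$ contributes to the coefficient of $v_{\mu_a}$ only from the component of $\xi$
in $V_{\mu,r}$, where $\mu=\mu_a-\sum_br_b\rho_{i,b}$ and $r=|\mu_a|^2/2+\sum_br_bj_b$. By
\eqref{eq:gram} and \eqref{eq:pairings},
\[ \frac{|\mu|^2}2-r=\frac12\Big(\sum_br_b\Big)^2+\frac12\sum_br_b^2-r_a . \]
This is positive, and so $V_{\mu,r}=0$, unless $\mathbf r$ is zero or the $a$-th unit vector. The
first case contributes $\pi(\xi)_a$. In the second case $V_{\mu,r}$ is spanned by $v_{\nu_i}$, and
$e_{\rho_{i,a}}t^{j_a}v_{\nu_i}=\pm v_{\mu_a}$ by Claim~\ref{claim:extremal} and
\eqref{eq:pairings}. The sign is irrelevant in characteristic two, so this case contributes
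$z_a\sigma_i(\xi)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:e8}]
By Claim~\ref{claim:twist}, the function $f_\xi(g)=\pi(g\xi)$ is a section for every $\xi\in M$. It
remains to find $2^k$ of these that are linearly independent.

For $l\in[k]$ let $y_l=x_\theta(t^{2l-1})-1$. By Claim~\ref{claim:root}, these lie in the group
algebra $\F_q[G]$. They commute, and $y_l^2=0$ because the characteristic is two. For
$T\subseteq[k]$ put $y_T=\prod_{l\in T}y_l$.

Each $y_l$ acts as $e_\theta t^{2l-1}$ plus higher divided powers. Passing from weight $-k\theta$ to
weight $0$ uses exactly $k$ factors $e_\theta$. So the coefficient of $v_0$ in $y_{[k]}v$ comes only
from $\prod_{l=1}^k(e_\theta t^{2l-1})\,v$. By Claim~\ref{claim:extremal},
$e_\theta t^{2l-1}v_{-l\theta}=\pm v_{-(l-1)\theta}$. Since $\mu_1=0$, we get $\pi(y_{[k]}v)_1=1$.

Suppose that $\sum_Tc_Tf_{y_Tv}=0$ with some $c_T\ne0$. Then $\sum_Tc_T\,\pi(y\,y_Tv)=0$ for all
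$y\in\F_q[G]$. Let $T_0$ be minimal with $c_{T_0}\ne0$, and take $y=y_{[k]\setminus T_0}$. We have
$y\,y_T=0$ unless $T\subseteq T_0$, so the sum equals $c_{T_0}\pi(y_{[k]}v)\ne0$. This is a
contradiction. Hence the sections $f_{y_Tv}$ are independent, and $\dim\cL\ge2^k$.
\end{proof}

\appendix

\section{Almost orthogonality of the subgroups}\label{app:angle}

The argument follows \cite{DJ02,EJ10}. We include it to have a statement in the form we need.

\begin{proof}[Proof of Lemma~\ref{lem:angle}]
Let $G$ act on the complex space $\ell^2(G)$ by left translation. For a subgroup $X$, write $P_X$ for
the projection onto its invariant vectors. Put $\zeta=q^{-1/2}$. Call a subgroup \emph{basic} if it
equals $x_i(Z)$ for some $i$ and some $\F_q$-subspace $Z\subseteq U^*$.

\emph{Two basic subgroups.} We show that $\norm{P_XP_{X'}-P_{\spn{X,X'}}}\le\zeta$ for $X=x_i(Z)$
and $X'=x_j(Z')$. It suffices to work in an irreducible representation of $\spn{X,X'}$. There
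$[x_i(z),x_j(z')]$ acts as a scalar $\chi(z,z')$, which is a character in each variable and satisfies
$\chi(cz,z')=\chi(z,cz')$. Hence
\[ Z_0=\{z\in Z:\chi(z,z')=1\text{ for all }z'\in Z'\} \]
is an $\F_q$-subspace. If $Z_0=Z$, the two subgroups commute in this representation and the
difference is zero. Otherwise there is no invariant vector. For $z\notin Z_0$, the element $x_i(z)$
sends $X'$-invariant vectors to eigenvectors of a nontrivial character of $X'$, so
$P_{X'}x_i(z)P_{X'}=0$. Therefore
$\norm{P_XP_{X'}}^2=\norm{P_{X'}P_XP_{X'}}\le|Z_0|/|Z|\le1/q$.

\emph{Several basic subgroups.} Let $P_1,\dots,P_r$ be the projections for $r\le2m$ basic subgroups,
and let $P$ be the projection for the group they generate. We show that
\begin{equation}\label{eq:product}
 \norm{P_1\cdots P_r-P}\le4r^2\zeta .
\end{equation}
Put $\Delta_a=1-P_a$ and $\Delta=\sum_a\Delta_a$. On the orthogonal complement of the common
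invariant vectors of $P_a$ and $P_b$, we have $\norm{P_a+P_b}\le1+\norm{P_aP_b}\le1+\zeta$. Thus
$(\Delta_a+\Delta_b)^2\succeq(1-\zeta)(\Delta_a+\Delta_b)$, that is,
\[ \Delta_a\Delta_b+\Delta_b\Delta_a\succeq-\zeta(\Delta_a+\Delta_b). \]
Summing over pairs gives $\Delta^2\succeq(1-r\zeta)\Delta\succeq\frac12\Delta$. Hence
$\Delta\succeq\frac12(1-P)$.

Let $T=P_1\cdots P_r$. Since $\norm{P_aP_b-P_bP_a}\le2\zeta$, moving $P_a$ to the front of $T$ shows
that $\norm{\Delta_aT}\le2r\zeta$. So $\norm{(1-P)T}\le2\norm{\Delta T}\le4r^2\zeta$. As $PT=P$, this
proves \eqref{eq:product}.

\emph{Conclusion.} Each of $G_A$ and $G_{A'}$ is generated by $m$ basic subgroups. These $2m$
subgroups together generate $G_{A\cap A'}$, because the annihilator of $A\cap A'$ is the sum of the
annihilators of $A$ and $A'$. Applying \eqref{eq:product} three times gives the bound
$(4+4+16)m^2\zeta$.
\end{proof}

\section{The pseudorandom labeling}\label{app:labels}

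\begin{proof}[Proof of Lemma~\ref{lem:labels}]
Let $r=4(d+2)$. Choose the labels uniformly and $r\gamma$-wise independently. Fix $F$ of dimension
$j\le d$ and a function $\cC(F)\to\Lambda$, and let $X$ count the vectors $y\notin F$ with this
profile.

For each $y$ the subspaces $C_y$ are distinct, so $\E X=(2^s-|F|)L^{-\gamma_j}$. Since
$C_y+F=F+\spn y$, vectors in different cosets of $F$ involve disjoint families of at most $\gamma$
subspaces. Grouping by cosets writes $X$ as a sum of at most $2^s$ variables that are $r$-wise
independent and take values in $[0,2^d]$. In the expansion of the $r$-th central moment of $X$, a
term vanishes unless each of its variables occurs at least twice. So this moment is $O_d(2^{sr/2})$,
and Markov's inequality gives
\[ \Pr\big[\,|X-\E X|>2^{3s/4}\,\big]=O_d(2^{-s(d+2)}). \]
For $b$ large, there are at most $2^{sd}L^\gamma\le2^{s(d+1)}$ choices of $F$ and a profile. By the
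union bound, some labeling has $|X-\E X|\le2^{3s/4}$ for all of them. For $b$ large we also have
$2^{3s/4}+2^d\le\varepsilon2^sL^{-\gamma}$, so this labeling has the required property.

To find it, encode each subspace by its reduced echelon basis, padded with zeros, as an element of
$\F_{2^{s(d+1)}}$. Take as its label the first $\log_2L$ bits of the value of a random polynomial of
degree less than $r\gamma$. These labels are $r\gamma$-wise independent. There are $2^{O_d(s)}$
polynomials, and each can be tested in time $2^{O_d(s)}$.
\end{proof}

\end{document}
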